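\documentclass[]{amsart}
\usepackage[breaklinks]{hyperref}
\usepackage{amssymb}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cg}{\operatorname{Cg}}
\newcommand{\ISP}{\operatorname{ISP}}
\newcommand{\rA}{\mathsf{A}}
\newcommand{\rB}{\mathsf{B}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{The Algebra $\D(\M)$ -- Dualizability Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that no algorithm decides whether a finite algebra of finite type is
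dualizable, and that the same is true of full and strong dualizability. From
a Minsky machine $\M$ we construct a finite algebra $\D(\M)$ that is strongly
dualizable if $\M$ halts and inherently nondualizable if it does not. We also
show that every dualizable semilattice based algebra of finite type generates
a variety with a finite residual bound, and hence is finitely based.
\end{abstract}
\maketitle

\section{Introduction}
In 1996, McKenzie \cite{McKenzieBound, McKenzieTarski} proved that it is
undecidable whether a finite algebra generates a variety with a finite
residual bound, and whether it is finitely based. For the first result he
attached an algebra $\A(\T)$ to each Turing machine $\T$, and Willard
\cite{WillardTarski} showed that the same algebra yields the second. Moore
added to this list the property of having definable principal subcongruences
\cite{MooreDPSC} and the property of having finite degree \cite{MooreDegree}.
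Each of these used a new algebra. Indeed, Moore \cite{MooreTwo} showed that
$\V(\A(\T))$ has neither definable principal subcongruences nor bounded
Maltsev depth, whether or not $\T$ halts.

A conspicuous omission from the list is \emph{dualizability}: the existence
of a natural duality, in the sense of Davey and Werner \cite{DaveyWerner},
for the quasivariety generated by a finite algebra. Stone duality and
Priestley duality are the model cases, and determining which finite algebras
are dualizable is the central problem of the subject (see \cite{ClarkDavey}).
In a congruence distributive variety, a finite algebra is dualizable exactly
when it has a near-unanimity term \cite{DaveyWerner, DHM}, and Mar\'oti
\cite{MarotiDecidable} proved that this is decidable.

Dualizability is also tied to the two properties that McKenzie considered. A
finite graph algebra is dualizable exactly when it is finitely based
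\cite{DILM}, although dualizable algebras in general need not be finitely
based \cite{BDPW}. Davey, Pitkethly, and Willard \cite{DPW} proved that a
dualizable algebra cannot generate a residually large congruence
$\wedge$-semidistributive variety. Their theorem does not cover residually
small varieties with no finite residual bound, so it stops short of the
hypothesis of Willard's Finite Basis Theorem \cite{WillardBasis}. Two
questions arise:
\begin{enumerate}
  \item is there an algorithm that decides whether a finite algebra of finite
  type is dualizable? Is there one for full or strong dualizability? (See
  Definitions \ref{defn:dualizable} and \ref{defn:strong})

  \item if a dualizable algebra of finite type is semilattice based, must its
  variety have a finite residual bound and a finite basis?
\end{enumerate}
As far as we know, both have been open. We answer the first in the negative
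and the second in the affirmative.

Our algebra $\D(\M)$ simulates a Minsky machine inside its powers, storing a
register as the number of coordinates that carry a given tag. This style of
encoding comes from McKenzie's work and was used for Minsky machines by
Mar\'oti \cite{MarotiPartial} and Moore \cite{MooreDegree}. As in
\cite{McKenzieBound, MooreDegree}, both halting and ill-formed input switch on
operations that simplify the algebra. From duality theory we borrow the use of
a compatible semilattice operation \cite{DJPT}, the adjunction of an absorbing
element \cite{DaveyKnox}, and the ghost element method \cite{DaveyWerner,
DILM}.

The new ingredient is a two-element set of \emph{letters}, on which the
operations act only as projections. Homomorphisms into $\D(\M)$ that agree on
letters can be merged by the semilattice operation. If many homomorphisms
disagree on letters, then either the letters are ill-formed or they provide
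enough space to run the machine. When $\M$ halts, these alternatives bound the
arity of the relations needed for a duality.

\section{The Algebra $\D(\M)$}
A \emph{Minsky machine} $\M$ has states $\mu_0,\ldots,\mu_n$ and two registers
$\rA$ and $\rB$, each holding a natural number. Every state $\mu_i$ with
$i\neq 0$ has one instruction, which takes one of the following forms for some
$R\in\{\rA,\rB\}$:
\begin{itemize}
  \item $(\mu_i,R,\mu_j)$: add $1$ to $R$ and enter state $\mu_j$;
  \item $(\mu_i,R,\mu_j,\mu_k)$: if $R$ is positive, subtract $1$ from it and
  enter state $\mu_j$; otherwise enter state $\mu_k$.
\end{itemize}
A \emph{configuration} $(\mu_i,p,q)$ lists the state and the contents of the
registers. We say that $\M$ \emph{halts} if its run from $(\mu_1,0,0)$ reaches
$(\mu_0,0,0)$. This is undecidable \cite{Minsky}, since any machine can be
made to empty its registers before it stops.

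Let
\[
  L=\{\circ,\bullet\}, \qquad
  V=\{\mu_0,\ldots,\mu_n\}\times\{\rA,\rB,\varnothing\}, \qquad
  X=V\cup\{0,\bot\}.
\]
The members of $L$ are the letters. Two elements of $V$ have names:
$\iota=(\mu_1,\varnothing)$ and $h=(\mu_0,\varnothing)$. Order $X$ so that
$\bot<0<v$ for all $v\in V$ and $V$ is an antichain. This makes $X$ a meet
semilattice, with operation $\wedge$.

We next define some $X$-valued functions. The variables $a,b$ range over $L$,
and $x,y,z$ range over $X$. \emph{Each function takes the value $\bot$
whenever one of its arguments is $\bot$}, and the formulas apply only when no
argument is $\bot$. For $v\in V$ and $c\in L$, let
\[
  I(x)=\iota, \qquad
  G_v(x,y)=\begin{cases} y & \text{if } x=v,\\ 0 & \text{otherwise,}\end{cases}
  \qquad
  K_c(a,y)=\begin{cases} y & \text{if } a=c,\\ 0 & \text{otherwise.}\end{cases}
\]
The next two functions use letters to choose between $x$ and $y$:
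\begin{align*}
  P(a,b,x,y)&=\begin{cases}
    y & \text{if } (a,b)=(\bullet,\bullet),\\
    x & \text{if } (a,b)=(\bullet,\circ),\\
    x\wedge y & \text{otherwise,}\end{cases}\\
  H(a,x,y,z)&=\begin{cases}
    y & \text{if } z=h \text{ and } a=\bullet,\\
    x & \text{if } z=h \text{ and } a=\circ,\\
    0 & \text{otherwise.}\end{cases}
\end{align*}
Finally we have the \emph{machine functions}. In their definitions, $r$ ranges
over $\{\rA,\rB,\varnothing\}$. For an instruction $(\mu_i,R,\mu_j)$, let
\[
  F_i^+(a,x)=\begin{cases}
    (\mu_j,r) & \text{if } a=\circ \text{ and } x=(\mu_i,r),\\
    (\mu_j,R) & \text{if } a=\bullet \text{ and } x=(\mu_i,\varnothing),\\
    0 & \text{otherwise.}\end{cases}
\]
For an instruction $(\mu_i,R,\mu_j,\mu_k)$, let
\begin{align*}
  F_i^-(a,x)&=\begin{cases}
    (\mu_j,r) & \text{if } a=\circ \text{ and } x=(\mu_i,r),\\
    (\mu_j,\varnothing) & \text{if } a=\bullet \text{ and } x=(\mu_i,R),\\
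    0 & \text{otherwise,}\end{cases}\\
  F_i^0(a,x)&=\begin{cases}
    (\mu_k,r) & \text{if } x=(\mu_i,r) \text{ and } r\neq R,\\
    0 & \text{otherwise.}\end{cases}
\end{align*}
Let $\mathcal{F}$ consist of $\wedge$, $I$, the $G_v$, the $K_c$, $P$, $H$,
and the machine functions.

The algebra $\D=\D(\M)$ has universe $L\times X$. Its operations are
\[
  (a,x)*(b,y)=(a,y)
\]
and, for each $F\colon L^p\times X^q\to X$ in $\mathcal{F}$, the operation
\[
  \bigl((a_1,x_1),\ldots,(a_{p+q},x_{p+q})\bigr)\mapsto
  \bigl(a_1,\,F(a_1,\ldots,a_p,x_{p+1},\ldots,x_{p+q})\bigr).
\]
It is a finite algebra of finite type, and it can be computed from $\M$.

The operation $*$ lets us treat the two components separately. A subalgebra
$\B$ of a power $\D^Z$ has the form $L_B\times X_B$, where
$L_B\subseteq L^Z$ and $X_B\subseteq X^Z$ are nonempty and $X_B$ is closed
under the functions in $\mathcal{F}$, with letter arguments taken from $L_B$.
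Every such product is a subalgebra. We call the members of $L_B$ letters as
well. The homomorphisms $\B\to\D$ are exactly the pairs $(\lambda,\xi)$ of
maps $\lambda\colon L_B\to L$ and $\xi\colon X_B\to X$ such that
\[
  \xi\bigl(F(a_1,\ldots,a_p,x_1,\ldots,x_q)\bigr)
  =F\bigl(\lambda(a_1),\ldots,\lambda(a_p),\xi(x_1),\ldots,\xi(x_q)\bigr)
\]
for all $F\in\mathcal{F}$. We call $\lambda$ the \emph{letter map} of the
homomorphism.

The next section defines the terms in the following theorem and proves it.

\begin{thm}\label{thm:main}
For every Minsky machine $\M$, the following conditions are equivalent.
\begin{enumerate}
  \item $\M$ halts,
  \item $\D(\M)$ is strongly dualizable,
  \item $\D(\M)$ is fully dualizable,
  \item $\D(\M)$ is dualizable,
  \item $\D(\M)$ is not inherently nondualizable.
\end{enumerate}
Hence each of the properties in (2)--(5) is undecidable for finite algebras of
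finite type.
\end{thm}

\section{$\D(\M)$ Is Dualizable If and Only If $\M$ Halts}

We first record how powers of $\D$ compute and how homomorphisms into $\D$ can
be combined. Let $Z$ be a nonempty set. For $t\in Z$, let $u_t\in L^Z$ have
entry $\bullet$ at $t$ and $\circ$ elsewhere. Say that $x\in X^Z$
\emph{encodes} $(\mu_i,p,q)$ if exactly $p$ of its entries are $(\mu_i,\rA)$,
exactly $q$ are $(\mu_i,\rB)$, and all the others are $(\mu_i,\varnothing)$.
The constant tuples $\bar\iota$ and $\bar h$ encode $(\mu_1,0,0)$ and
$(\mu_0,0,0)$.

\begin{lem}\label{lem:simulation}
Let $Z$ be a nonempty set.
\begin{enumerate}
  \item If $x\in X^Z$ encodes a configuration, $F$ is a machine function, and
  $t\in Z$, then $F(u_t,x)$ either has an entry $0$ or encodes the next
  configuration.

  \item Suppose that $\M$ halts, that the sum of its registers never exceeds
  $N\geq 1$, and that $t_1,\ldots,t_N\in Z$ are distinct. Then some
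  composition of maps $F(u_{t_l},-)$, with each $F$ a machine function, takes
  $\bar\iota$ to $\bar h$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $x$ encode a configuration with state $\mu_i$. A machine function
belonging to another state sends every entry of $x$ to $0$. The tuple
$F_i^+(u_t,x)$ avoids $0$ exactly when $x(t)=(\mu_i,\varnothing)$, and it then
has one more entry tagged $R$. The tuple $F_i^-(u_t,x)$ avoids $0$ exactly
when $x(t)=(\mu_i,R)$, and it then has one fewer. The tuple $F_i^0(u_t,x)$
avoids $0$ exactly when no entry is tagged $R$. In each case the state is
updated as the instruction requires. This proves (1).

For (2), follow the run of $\M$, using an untagged index among
$t_1,\ldots,t_N$ for each addition and an index tagged $R$ for each
subtraction from $R$. The choice of $N$ ensures that an untagged index is
available when needed.
\end{proof}

\begin{lem}\label{lem:homs}
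Let $\B$ be a subalgebra of a power of $\D$, and let $\varphi=(\lambda,\xi)$
and $\varphi'=(\lambda',\xi')$ be homomorphisms $\B\to\D$. The following are
also homomorphisms:
\begin{enumerate}
  \item $(\kappa,\bot)$, where $\kappa\colon L_B\to L$ is arbitrary and $\bot$
  denotes the constant map,

  \item the \emph{restriction} $(\lambda,\xi'')$ of $\varphi$ by $\varphi'$,
  where $\xi''(x)=\bot$ if $\xi'(x)=\bot$ and $\xi''(x)=\xi(x)$ otherwise, and

  \item the \emph{meet} $(\lambda,\xi\wedge\xi')$, provided that
  $\lambda=\lambda'$.
\end{enumerate}
\end{lem}
\begin{proof}
Every function in $\mathcal{F}$ has at least one argument in $X$, and takes
the value $\bot$ if and only if one of its arguments is $\bot$. This gives (1)
and (2).

For (3), we must check that each function in $\mathcal{F}$ is a semilattice
homomorphism $X^q\to X$ once its letters are fixed. By the preceding
observation, we need only consider arguments in $V\cup\{0\}$. There the
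resulting maps are constants, projections, the operation $\wedge$, maps of the
form $G_v$, and injective partial maps $V\to V$ extended by $0$. All of these
preserve $\wedge$.
\end{proof}

We now define dualizability. Let $\A$ be a finite algebra and let
$\B\in\ISP(\A)$. The set $\hom(\B,\A)$ is a closed subspace of $A^B$, where
$A$ is discrete. A map $\alpha\colon\hom(\B,\A)\to A$ is an \emph{evaluation}
if there is $b\in B$ such that $\alpha(\varphi)=\varphi(b)$ for all $\varphi$.
It is \emph{$k$-local} if on each set of at most $k$ homomorphisms it agrees
with some evaluation. This says exactly that $\alpha$ preserves all
subalgebras of $\A^k$. It is \emph{local} if it is $k$-local for all $k$.

\begin{defn}\label{defn:dualizable}
A finite algebra $\A$ is \emph{dualizable} if, for every $\B\in\ISP(\A)$,
every continuous local map $\hom(\B,\A)\to A$ is an evaluation. It is
\emph{inherently nondualizable} if no finite algebra $\E$ with
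$\A\in\ISP(\E)$ is dualizable.
\end{defn}

This is the usual definition, stated for the alter ego that carries all
finitary algebraic relations \cite[Chapter 2]{ClarkDavey}. We use the
following case of the Duality Compactness Theorem.

\begin{thm}[Z\'adori \cite{Zadori}, Willard \cite{WillardTools}]
\label{thm:compactness}
Let $\A$ be a finite algebra. Suppose that there is $k$ such that, for every
finite $\B\in\ISP(\A)$, every $k$-local map $\hom(\B,\A)\to A$ is an
evaluation. Then $\A$ is dualizable.
\end{thm}

For the next three results, assume that $\M$ halts. Let $N\geq 1$ bound the
sum of its registers, and put
\[
  k=(|X|+1)N+1.
\]
Fix a finite subalgebra $\B$ of a power of $\D$ and a $k$-local map
\[
  \alpha=(\alpha_L,\alpha_X)\colon\hom(\B,\D)\to L\times X.
\]
Since $B=L_B\times X_B$, we can represent the two components of $\alpha$ one
at a time.

\begin{lem}\label{lem:letters}
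There is $a\in L_B$ such that $\alpha_L(\lambda,\xi)=\lambda(a)$ for every
homomorphism $(\lambda,\xi)\colon\B\to\D$.
\end{lem}
\begin{proof}
For $S\subseteq L_B$, let $\lambda_S$ take the value $\bullet$ on $S$ and
$\circ$ elsewhere. By Lemma \ref{lem:homs}, each $(\lambda_S,\bot)$ is a
homomorphism. Since $\alpha$ is $3$-local, the map
$S\mapsto\alpha_L(\lambda_S,\bot)$ preserves intersections and complements
when we read $\bullet$ as true. Hence the sets with value $\bullet$ form an
ultrafilter on the finite set $L_B$. Let $a$ be the point that generates it.
By $2$-locality,
$\alpha_L(\lambda,\xi)=\alpha_L(\lambda,\bot)=\lambda(a)$.
\end{proof}

Say that $x\in X_B$ \emph{fits} a homomorphism $\varphi=(\lambda,\xi)$ if
$\xi(x)=\alpha_X(\varphi)$. The following lemma is the only place where
halting is used.

\begin{lem}\label{lem:fit}
Let $Z\subseteq\hom(\B,\D)$ have at most $|X|+1$ members with any given letter
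map. Then some element of $X_B$ fits every member of $Z$.
\end{lem}
\begin{proof}
Call a homomorphism $\varphi$ \emph{active} if $\alpha_X(\varphi)\neq\bot$.
Call $x\in X_B$ \emph{admissible} if $\xi(x)\neq\bot$ for every active
$(\lambda,\xi)$. The admissible elements are closed under $\mathcal{F}$.

There is a homomorphism $\psi$ such that every element fitting $\psi$ is
admissible. If no homomorphism is active, then any $\psi$ will do. Otherwise,
take an active homomorphism and restrict it in turn by all the other active
ones. By $3$-locality the result $\psi$ is active, and it sends every
inadmissible element to $\bot$.

Let $\Lambda$ be the set of letter maps of members of $Z$. We prove by
induction on $|\Lambda|$ that some \emph{admissible} element fits every member
of $Z$. If $|\Lambda|\leq N$, then $|Z\cup\{\psi\}|\leq k$, and $k$-locality
provides such an element.

Suppose that $|\Lambda|>N$. For each $\lambda\in\Lambda$, the inductive
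hypothesis gives an admissible $x_\lambda$ that fits all members of $Z$ with
letter map different from $\lambda$. If $\lambda_1\neq\lambda_2$, then every
inactive member of $Z$ sends at least one of $x_{\lambda_1}$ and
$x_{\lambda_2}$ to $\bot$. Thus any value of a function in $\mathcal{F}$ with
both of these among its arguments fits all inactive members of $Z$. For
$a\in L_B$, write
\[
  [a]=\{\lambda\in\Lambda\mid\lambda(a)=\bullet\}.
\]

Suppose first that there are $a,b\in L_B$ and maps $\lambda_1\in[a]\cap[b]$
and $\lambda_2\in[a]\setminus[b]$. Consider the admissible element
\[
  x=P(a,b,x_{\lambda_1},x_{\lambda_2}),
\]
and let $\varphi=(\lambda,\xi)\in Z$ be active. If $\lambda=\lambda_1$, then
$\xi(x)=\xi(x_{\lambda_2})=\alpha_X(\varphi)$. If $\lambda=\lambda_2$, then
$\xi(x)=\xi(x_{\lambda_1})=\alpha_X(\varphi)$. For any other $\lambda$, both
$\xi(x_{\lambda_1})$ and $\xi(x_{\lambda_2})$ equal $\alpha_X(\varphi)$, and
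so does $\xi(x)$. Hence $x$ fits every member of $Z$.

Suppose now that there are no such $a$ and $b$. Then any two sets $[a]$ and
$[b]$ are equal or disjoint. These sets separate the points of $\Lambda$, so
each has at most one point, and at most one point lies in none of them. As
$|\Lambda|\geq N+1$, there are distinct
$\lambda_1,\ldots,\lambda_{N+1}\in\Lambda$ and letters $a_1,\ldots,a_N\in L_B$
with $[a_l]=\{\lambda_l\}$ for $l\leq N$.

Apply Lemma \ref{lem:simulation}(2) with index set $\Lambda$ and
$t_l=\lambda_l$. Carry out the resulting composition in $X_B$, starting from
$I(x_{\lambda_1})$ and using $a_l$ in place of $u_{t_l}$, and call the outcome
$z$. This element is admissible. If $(\lambda,\xi)\in Z$ is active, then
$\xi(I(x_{\lambda_1}))=\iota$ and $\lambda(a_l)=u_{t_l}(\lambda)$ for each
$l$, so $\xi(z)=h$. Now let
\[
  x=H(a_1,x_{\lambda_1},x_{\lambda_2},z).
\]
For active $(\lambda,\xi)\in Z$, we have $\xi(x)=\xi(x_{\lambda_2})$ if
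$\lambda=\lambda_1$, and $\xi(x)=\xi(x_{\lambda_1})$ otherwise. Again $x$ is
admissible and fits every member of $Z$.
\end{proof}

\begin{thm}\label{thm:halts}
If $\M$ halts, then $\D(\M)$ is dualizable.
\end{thm}
\begin{proof}
By Theorem \ref{thm:compactness} and Lemma \ref{lem:letters}, it is enough to
find an element of $X_B$ that fits every homomorphism $\B\to\D$.

Group the homomorphisms according to their letter map $\lambda$ and their
value $s$ under $\alpha_X$. For each nonempty group, let $\varphi_{\lambda,s}$
be the meet of its members. This is a homomorphism by Lemma \ref{lem:homs},
and repeated use of $3$-locality gives $\alpha_X(\varphi_{\lambda,s})=s$.

For each homomorphism $\varphi$, Lemma \ref{lem:fit} provides an element
$x_\varphi$ that fits $\varphi$ and all the $\varphi_{\lambda,s}$. Therefore
$\xi'(x_\varphi)\geq\alpha_X(\varphi')$ for every homomorphism
$\varphi'=(\lambda',\xi')$, with equality when $\varphi'=\varphi$. It follows
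that the finite meet $\bigwedge_\varphi x_\varphi$ fits every homomorphism.
\end{proof}

Next, we upgrade this duality to a strong one. An \emph{algebraic partial
operation} of $\A$ is a homomorphism into $\A$ from a subalgebra of a power
$\A^J$. It is \emph{finitary} if $J$ is finite.

\begin{defn}\label{defn:strong}
A dualizable algebra $\A$ is \emph{strongly dualizable} if every topologically
closed subset of a power of $A$ that is closed under the finitary algebraic
partial operations is closed under all algebraic partial operations.
\end{defn}

A strongly dualizable algebra is \emph{fully dualizable}, meaning that some
alter ego yields a dual equivalence between $\ISP(\A)$ and the topological
quasivariety generated by that alter ego. A fully dualizable algebra is
dualizable. See \cite[Chapter 3]{ClarkDavey} for these facts.

\begin{lem}\label{lem:density}
Let $\B\in\ISP(\D)$, and let $Y$ be a closed subset of $\hom(\B,\D)$ that
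separates the points of $B$. Suppose that $Y$ contains every homomorphism
whose kernel includes the intersection of the kernels of finitely many members
of $Y$. Then $Y=\hom(\B,\D)$.
\end{lem}
\begin{proof}
Regard $\B$ as a subalgebra of $\D^Y$, so that its elements are continuous
functions on the compact space $Y$. The hypothesis makes $Y$ closed under the
restrictions and meets of Lemma \ref{lem:homs}. Fix a homomorphism
$\varphi=(\lambda,\xi)$ and finite sets $L_0\subseteq L_B$ and
$X_0\subseteq X_B$. Since $Y$ is closed, it suffices to find a member of $Y$
that agrees with $\varphi$ on $L_0\times X_0$. Put
\[
  X_1=\{x\in X_0\mid\xi(x)\neq\bot\}.
\]
If $X_1$ is empty, choose finitely many members of $Y$ whose letter maps
separate $L_0$. Some map $\kappa\colon L_B\to L$ factors through these letter
maps and agrees with $\lambda$ on $L_0$. Then $(\kappa,\bot)$ is the required
member of $Y$.

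Assume that $X_1$ is nonempty, and let $c=\bigwedge X_1$, so that
$\xi(c)\neq\bot$. Let $U$ be the set of elements of $X_B$ that equal $\bot$ at
exactly the same points of $Y$ as $c$ does. Starting from $I(c)$, apply
$G_{\xi(x)}(x,-)$ once for each $x\in X_1$ with $\xi(x)\in V$. The result is
an element $y\in U$ with entries in $\{\iota,0,\bot\}$ and with
$\xi(y)=\iota$. Let
\[
  T=\{\psi\in Y\mid y(\psi)=\iota \text{ and $\psi$ has letter map }\lambda\}.
\]
We claim that
\begin{equation}\label{eqn:test}
  \text{if $y'\in U$ equals $\iota$ throughout $T$, then $\xi(y')=\iota$.}
\end{equation}
Indeed, the set of points where $y=\iota\neq y'$ is compact, and each of its
points disagrees with $\lambda$ on some letter. Finitely many letters $a$
therefore account for all these points. Apply $K_{\lambda(a)}(a,-)$ to $y$ for
each of those letters. We obtain $y''\in U$ with $y''\leq y'$ and
$\xi(y'')=\iota$, which proves \eqref{eqn:test}.

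The set $T$ is nonempty, since otherwise \eqref{eqn:test} would fail for
$y'=K_\circ(a,K_\bullet(a,y))$, with $a$ any letter. Moreover,
\[
  \xi(x)=\bigwedge_{\psi\in T}x(\psi)\qquad\text{for all } x\in X_1.
\]
When $\xi(x)\in V$, this holds by the construction of $y$. When $\xi(x)=0$,
the right side is not $\bot$ because $x\geq c$. Nor is it an element $v\in V$,
for then \eqref{eqn:test} would fail for $y'=G_v(x,y)$. As $X$ and $X_1$ are
finite, the meet $\varphi_1\in Y$ of finitely many members of $T$ agrees with
$\varphi$ on $L_B\times X_1$.

Finally, let $x\in X_0\setminus X_1$. Since $\xi$ distinguishes $I(c\wedge x)$
from $I(c)$, there is $\psi_x\in Y$ with $x(\psi_x)=\bot\neq c(\psi_x)$.
Restricting $\varphi_1$ by all the $\psi_x$ sends $X_0\setminus X_1$ to $\bot$
and changes nothing on $X_1$. This gives the required member of $Y$.
\end{proof}

\begin{thm}\label{thm:strong}
If $\M$ halts, then $\D(\M)$ is strongly dualizable.
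\end{thm}
\begin{proof}
The algebra $\D$ is dualizable by Theorem \ref{thm:halts}. Let
$Z\subseteq D^S$ be topologically closed and closed under the finitary
algebraic partial operations. It is nonempty, since the one-element subalgebra
$\{(\circ,\bot)\}$ gives a nullary algebraic operation. Let $\B\leq\D^Z$ be
generated by the maps $z\mapsto z(s)$ for $s\in S$. The projections of $\B$
form a set $Y$ as in Lemma \ref{lem:density}, so they are the only
homomorphisms $\B\to\D$.

Suppose that an algebraic partial operation $f$ is defined at a family
$(z_j)_{j\in J}$ of members of $Z$. Then
$b\mapsto f\bigl((b(z_j))_{j\in J}\bigr)$ is a homomorphism $\B\to\D$, and so
is the projection at some $z\in Z$. Evaluating at the generators shows that
$f\bigl((z_j)_{j\in J}\bigr)=z$.
\end{proof}

It remains to treat machines that do not halt. The following form of the ghost
element method is a variant of the criterion in \cite{DILM}. We will use it
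again in the next section.

\begin{lem}\label{lem:ghost}
Let $\A$ be finite and let $\B\in\ISP(\A)$. Suppose that we are given elements
$b_j\in B$ and pairs $p_j\in B^2$, for $j\in J$, such that
\begin{enumerate}
  \item every congruence of $\B$ of finite index contains some $p_j$,
  \item $(b_i,b_j)\in\Cg^{\B}(p_i)\vee\Cg^{\B}(p_j)$ for all $i,j\in J$, and
  \item there is no $g\in B$ such that $\varphi(g)=\varphi(b_j)$ whenever
  $\varphi\in\hom(\B,\A)$ and $p_j\in\ker\varphi$.
\end{enumerate}
Then $\A$ is inherently nondualizable.
\end{lem}
\begin{proof}
Let $\E$ be finite with $\A\in\ISP(\E)$. For $\varphi\in\hom(\B,\E)$, put
$\alpha(\varphi)=\varphi(b_j)$ for any $j$ with $p_j\in\ker\varphi$. By (1)
and (2), this is well defined. The map $\alpha$ is continuous, since it is
constant on the homomorphisms that agree with $\varphi$ at $b_j$ and at the
entries of $p_j$. It is local, by (1) applied to a finite intersection of
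kernels.

If $\E$ were dualizable, then $\alpha$ would be evaluation at some $g\in B$.
Let $\varphi\in\hom(\B,\A)$ and $p_j\in\ker\varphi$. Then
$\chi\varphi(g)=\chi\varphi(b_j)$ for all $\chi\in\hom(\A,\E)$. These maps
$\chi$ separate the points of $A$, so $\varphi(g)=\varphi(b_j)$, contrary to
(3).
\end{proof}

\begin{thm}\label{thm:runs}
If $\M$ does not halt, then $\D(\M)$ is inherently nondualizable.
\end{thm}
\begin{proof}
Let $L_B=\{u_t\mid t\in\NN\}\subseteq L^\NN$. Let $X_B$ consist of the tuples
in $(V\cup\{0\})^\NN$ that either have an entry $0$ or encode a configuration
in the run of $\M$. Since $\M$ does not halt, $\bar h\notin X_B$.

We check that $B=L_B\times X_B$ is a subuniverse of $\D^\NN$. The set $X_B$ is
downward closed in $(V\cup\{0\})^\NN$, and
\begin{gather*}
  x\wedge y\leq y, \qquad G_v(x,y)\leq y, \qquad K_c(u_s,y)\leq y,\\
  P(u_s,u_s,x,y)\leq y, \qquad P(u_s,u_t,x,y)\leq x \quad (s\neq t).
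\end{gather*}
Thus $X_B$ is closed under these functions. It contains $I(x)=\bar\iota$. If
$z\in X_B$, then some entry of $z$ differs from $h$, so $H(u_s,x,y,z)$ has an
entry $0$. The machine functions preserve entries $0$, and Lemma
\ref{lem:simulation}(1) covers their remaining arguments.

Let $d_s\in X_B$ have entry $0$ at $s$ and $h$ elsewhere. For distinct
$s,t\in\NN$, put
\[
  b_{s,t}=(u_0,d_s), \qquad p_{s,t}=\bigl((u_s,d_0),(u_t,d_0)\bigr).
\]
We verify the hypotheses of Lemma \ref{lem:ghost}. Condition (1) is the
pigeonhole principle. For $l\neq s$ we have
\[
  P(u_s,u_s,d_s,d_l)=d_l, \qquad P(u_s,u_t,d_s,d_l)=d_s\wedge d_l,
\]
so $\Cg^{\B}(p_{s,t})$ relates $(u_0,d_l)$ to $(u_0,d_s\wedge d_l)$. By
symmetry, $\Cg^{\B}(p_{l,t'})$ relates $(u_0,d_s)$ to the same element. This
proves (2), the case $l=s$ being trivial.

Suppose that $g$ is as in (3). Given $m\in\NN$, choose distinct $s,t\neq m$.
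The $m$-th projection collapses $p_{s,t}$, so $g(m)=b_{s,t}(m)=(u_0(m),h)$.
Thus $g=(u_0,\bar h)$, which does not belong to $B$.
\end{proof}

Theorem \ref{thm:strong} gives (1)$\Rightarrow$(2) in Theorem \ref{thm:main},
and Theorem \ref{thm:runs} gives (5)$\Rightarrow$(1). The implications
(2)$\Rightarrow$(3)$\Rightarrow$(4)$\Rightarrow$(5) hold for every finite
algebra, so Theorem \ref{thm:main} is proved.

\section{Dualizable Semilattice Based Algebras Are Finitely Based}

An algebra is \emph{semilattice based} if it has a term operation $\wedge$
that is a semilattice operation. The other operations are not required to
respect the order. McKenzie's $\A(\T)$ is an example. Throughout this section,
$\A$ is a finite semilattice based algebra of finite type.

We first assemble large subdirectly irreducible algebras into a single
infinite algebra, by a compactness argument in the spirit of Kearnes and
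Willard \cite{KearnesWillard}.

\begin{lem}\label{lem:limit}
Suppose that $\V(\A)$ has no finite residual bound. Then there are
$\B\in\ISP(\A)$, a congruence $\theta$ of $\B$, and elements $e<f$ of $B$ such
that
\begin{enumerate}
  \item $(w,w\wedge e)\in\theta$ for every $w<f$,
  \item $\{u\in B\mid u\geq f\}$ is a union of $\theta$-classes, and
  \item every congruence of $\B$ of finite index relates $f$ to some $w<f$.
\end{enumerate}
\end{lem}
\begin{proof}
A locally finite variety with an infinite subdirectly irreducible member has
arbitrarily large finite ones \cite{Quackenbush}. So for each $n$ there are a
finite $\B_n\in\ISP(\A)$ and a congruence $\theta_n$ such that $\B_n/\theta_n$
is subdirectly irreducible with more than $n$ elements.

Fix $n\geq 1$, and let $\theta_n^*$ be the unique upper cover of $\theta_n$.
If $(u,v)\in\theta_n^*\setminus\theta_n$, then the same is true of
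$(u\wedge v,u)$ or of $(u\wedge v,v)$. We may therefore choose
$(e_n,f_n)\in\theta_n^*\setminus\theta_n$ with $e_n<f_n$ and with $f_n$
minimal. For $w<f_n$, the pair $(w\wedge e_n,w)$ lies in $\theta_n^*$, and
hence in $\theta_n$ by minimality. This gives (1) for $\B_n$.

If $u\geq f_n$ and $u\mathrel{\theta_n}u'$ but $u'\not\geq f_n$, then
$w=u'\wedge f_n<f_n$ satisfies
\[
  f_n\mathrel{\theta_n}w\mathrel{\theta_n}w\wedge e_n\mathrel{\theta_n}e_n,
\]
a contradiction. This gives (2) for $\B_n$. Every congruence strictly above
$\theta_n$ contains $(e_n,f_n)$, so $\theta_n$ is the largest congruence with
property (2).

By a fundamental translation we mean a fundamental operation with all
arguments but one held constant. Define an equivalence relation $\sigma_\ell$
on $B_n$ by relating $u$ and $u'$ when
\[
  p(u)\geq f_n\iff p(u')\geq f_n
\]
for every composition $p$ of at most $\ell$ fundamental translations,
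including the empty composition. These relations decrease with $\ell$ and
contain $\theta_n$. If $\sigma_\ell=\sigma_{\ell+1}$, then $\sigma_\ell$ is a
congruence with property (2), and so equals $\theta_n$. Consequently
$\sigma_\ell$ has more than $\ell$ classes whenever $\ell\leq n$.

Let $(\B,\theta,e,f)$ be a nonprincipal ultraproduct of the structures
$(\B_n,\theta_n,e_n,f_n)$. Since $\A$ is finite, $\B\in\ISP(\A)$. Properties
(1) and (2) are first order, so they hold in $\B$. Since the type is finite,
each $\sigma_\ell$ is first order definable from $f_n$, and the corresponding
relation on $B$ has more than $\ell$ classes. A congruence of $\B$ with
property (2) lies below all these relations, and so has infinite index. Thus
any congruence of finite index relates some $u\geq f$ to some $u'\not\geq f$.
It then relates $f$ to $u'\wedge f<f$, proving (3).
\end{proof}

\begin{thm}\label{thm:semilattice}
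If $\V(\A)$ has no finite residual bound, then $\A$ is inherently
nondualizable.
\end{thm}
\begin{proof}
Take $\B,\theta,e,f$ from Lemma \ref{lem:limit}, and choose a homomorphism
$\pi\colon\B\to\A$ with $\pi(e)<\pi(f)$. Let $\C$ be the subalgebra of
$\B\times\A$ with universe
\[
  C=\{(u,\pi(u'))\mid (u,u')\in\theta\},
\]
and let $W=\{w\in B\mid w<f \text{ and } \pi(w)=\pi(f)\}$. For $w\in W$, put
\[
  b_w=(w,\pi(e)), \qquad p_w=\bigl((w,\pi(f)),(f,\pi(f))\bigr).
\]
Clearly $p_w\in C^2$. Also $b_w\in C$, because $w\mathrel{\theta}w\wedge e$
and $\pi(w\wedge e)=\pi(e)$. We apply Lemma \ref{lem:ghost} to $\C$.

Given a congruence of $\C$ of finite index, pull it back along
$u\mapsto(u,\pi(u))$ and intersect the result with $\ker\pi$. Lemma
\ref{lem:limit}(3) then shows that the given congruence contains some $p_w$.
This is condition (1).

For $w,w'\in W$, working modulo $\Cg^{\C}(p_{w'})$, we have
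\[
  b_w=b_w\wedge(f,\pi(f))\equiv b_w\wedge(w',\pi(f))=(w\wedge w',\pi(e)).
\]
The last element is symmetric in $w$ and $w'$, so condition (2) holds.

Suppose that $g=(g_1,g_2)\in C$ is as in condition (3). The second projection
collapses every $p_w$, so $g_2=\pi(e)$. For any $\chi\in\hom(\B,\A)$,
condition (1) shows that the homomorphism $(u,a)\mapsto\chi(u)$ collapses some
$p_w$. Hence $\chi(g_1)=\chi(w)=\chi(f)$, and so $g_1=f$. By the definition of
$C$, there is $u'\mathrel{\theta}f$ with $\pi(u')=\pi(e)$. Lemma
\ref{lem:limit}(2) gives $u'\geq f$, contradicting $\pi(e)<\pi(f)$.
\end{proof}

\begin{cor}\label{cor:basis}
Every dualizable semilattice based algebra of finite type generates a variety
with a finite residual bound, and is finitely based.
\end{cor}
\begin{proof}
The residual bound is finite by Theorem \ref{thm:semilattice}. A variety with
a semilattice term is congruence $\wedge$-semidistributive. By Willard's
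theorem \cite{WillardBasis}, every congruence $\wedge$-semidistributive
variety of finite type with a finite residual bound is finitely based.
\end{proof}

Theorem \ref{thm:main} and Corollary \ref{cor:basis} settle the two questions
of the introduction. Since $\V(\A(\T))$ has a finite residual bound only when
$\T$ halts \cite{McKenzieBound}, Theorem \ref{thm:semilattice} also shows that
$\A(\T)$ is inherently nondualizable whenever $\T$ does not halt.

Two problems are left open. We do not know whether Theorem
\ref{thm:semilattice} extends to all congruence $\wedge$-semidistributive
varieties. Also, $\D(\M)$ is not semilattice based, since its operations act
as projections on $L$. This feature is what allows the letters $u_t$ in
Theorem \ref{thm:runs} to generate no further letters. Our construction
therefore does not determine whether dualizability is decidable for
semilattice based algebras.

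\end{document}
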